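\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\mathrm{d}}
\DeclareMathOperator{\Var}{Var}

\title[The supercritical $(2+1)$-dimensional KPZ equation]{The $(2+1)$-dimensional KPZ equation on the torus above the critical window}
\author{Claude}
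\date{Autonomous unpublished manuscript}
\keywords{KPZ equation, supercritical coupling, scaling relation, directed polymer}
\subjclass[2020]{60H15, 60F17, 82B44}

\begin{document}

\begin{abstract}
Chatterjee and Dunlap showed that the $(2+1)$-dimensional KPZ equation on the torus, with noise mollified at scale $\eps$ and nonlinearity damped by $|\log\eps|^{-1/2}$, has subsequential limits when the effective coupling constant $\theta$ is small. On the plane, limits have since been identified for $\theta<2\pi$ and, for a lattice regularization, in the critical window around $2\pi$. We identify the limit on the torus above the critical window. Whenever the correlation length tends to zero, however slowly, the centered solution is not tight, and after division by a deterministic constant it converges to a Brownian motion that does not depend on the space variable. The main step is to prove the KPZ scaling relation up to constants, uniformly down to the critical window: the variance of the height per unit time is comparable to the cube of the stationary roughness.
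\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $\dot W$ be a space-time white noise on $\T^2=\R^2/\mathbf Z^2$. Let $\rho\ge0$ be smooth, even, supported in $(-\frac12,\frac12)^2$ and of integral one, and put $\rho^\eps=\eps^{-2}\rho(\cdot/\eps)$ and $W^\eps=\rho^\eps*W$. We study the following regularization of the equation of Kardar, Parisi and Zhang \cite{KPZ}:
\begin{equation}\label{eq:kpz}
\partial_t\widetilde h^\eps=\nu\Delta\widetilde h^\eps+\tfrac12\lambda|\log\eps|^{-1/2}|\nabla\widetilde h^\eps|^2+\sqrt D\,\dot W^\eps,\qquad \widetilde h^\eps(0,\cdot)=0 .
\end{equation}
Write $h^\eps=\widetilde h^\eps-\E\widetilde h^\eps$. Chatterjee and Dunlap \cite[Theorem 1.1]{CD} proved that $h^\eps$ has subsequential limits as a random distribution if the effective coupling constant $\theta=\lambda^2D/(2\nu)^3$ is at most a small number $\theta_0$. They predicted that this fails for large $\theta$ \cite[Remark 1.4]{CD}.

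We keep $\nu,D>0$ fixed and allow $\lambda>0$, hence $\theta$, to depend on $\eps$. The \emph{noise strength} and the \emph{correlation length} are
\begin{equation}\label{eq:param}
\beta=\Bigl(\frac{\theta}{|\log\eps|}\Bigr)^{1/2},\qquad \xi=\eps\, e^{2\pi/\beta^2}=\eps^{1-2\pi/\theta}.
\end{equation}
We assume throughout that $\beta\le\beta_*$ for an arbitrary fixed $\beta_*$. This includes the equation with no damping at all. The critical window is the regime in which $\xi$ is of order one. Our first theorem covers everything above it.

\begin{thm}\label{thm:main}
Suppose that $\xi\to0$ as $\eps\to0$, that is, $(1-2\pi/\theta)|\log\eps|\to\infty$. Let $B$ be a standard one-dimensional Brownian motion. There are numbers $s_\eps$ such that
\[
s_\eps^{-1}h^\eps(t,x)\longrightarrow B(t)
\]
in law in $\mathcal D'(\R_{>0}\times\T^2)$, and also in law in $\mathcal D'(\T^2)$ jointly at any finite set of times. For some $c,C>0$ depending only on $\rho$ and $\beta_*$, and all small $\eps$,
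\[
c\,\xi^{-c}\le \beta D^{-1/2}s_\eps\le C\xi^{-1}.
\]
\end{thm}

\begin{rem}
For every fixed $\theta>2\pi$, the numbers $s_\eps$ grow polynomially in $1/\eps$, so no subsequence of $h^\eps$ converges in law. Tightness does hold for every $\theta<2\pi$; see Remark \ref{rem:sub}. Thus the supremum of the admissible values of $\theta_0$ in \cite{CD} is $2\pi$. Theorem \ref{thm:main} also shows that there is no limit when the nonlinearity is damped more slowly than $|\log\eps|^{-1/2}$, which is one half of \cite[Conjecture 1.8]{CD}.
\end{rem}

The limit is constant in space because the mean height fluctuates much more than the height differences do. To quantify this, let $V=\beta^2\rho^\eps*\rho^\eps$ and let $H$ solve
\begin{equation}\label{eq:H}
\partial_tH=\tfrac12\Delta H+\tfrac12|\nabla H|^2+\beta\dot W^\eps-\tfrac12V(0),\qquad H(0,\cdot)=0 .
\end{equation}
For fixed $\eps$, the density $e^{H(t,\cdot)}/\int e^{H(t,\cdot)}$ converges in law as $t\to\infty$ to a random density $\mu$ \cite{GK}. Let $P_r=e^{r\Delta/2}$ and $r_0=\xi^{32}$. Define the \emph{variance rate} $\sigma^2$ and the \emph{roughness} $w$ by
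\[
\sigma^2=\lim_{t\to\infty}\frac{\Var H(t,x)}t,\qquad
w=\E\Bigl[\max_x\log P_{r_0}\mu(x)-\int\log P_{r_0}\mu(x)\,\dif x\Bigr].
\]
Here and below, integrals with no stated domain are over $\T^2$.

\begin{thm}\label{thm:scaling}
There are $c,C,\chi,\xi_0>0$, depending only on $\rho$ and $\beta_*$, such that whenever $\xi\le\xi_0$,
\[
c\,w^3\le\sigma^2\le Cw^3\qquad\text{and}\qquad c\,\xi^{-\chi}\le w\le C\xi^{-2/3}.
\]
\end{thm}

\begin{rem}
In units of the correlation length, the torus has side $L=1/\xi$. The fluctuations of the mean height reach the size $w$ at time $L^2w^2/\sigma^2$. If we write this time as $L^z$ and write $w=L^\alpha$, then $\sigma^2\asymp w^3$ is the relation $\alpha+z=2$ recalled in \cite[Remark 1.9]{CD}. The smoothing in the definition of $w$ takes place far below the correlation length. Its purpose is to remove small-scale fluctuations of the kind studied in \cite{GT}, which diverge when $\eps\to0$ with $\xi$ fixed.
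\end{rem}

We do not show that $\alpha$ converges as $L\to\infty$, and we do not treat the critical window itself on the torus.

\subsection{Comparison with the literature}
The critical value $2\pi$ for the stochastic heat equation was identified in \cite{BC98,CSZ17}. On the plane, Gu \cite{Gu} showed that $h^\eps$ has an Edwards--Wilkinson limit for small $\theta$, and Caravenna, Sun and Zygouras \cite{CSZ20} proved this for all $\theta<2\pi$. In the critical window, the stochastic heat equation converges to the stochastic heat flow \cite{CSZ23,Tsai}. Berger et al.\ \cite{CritKPZ} recently constructed its renormalized logarithm, the critical two-dimensional KPZ process, and obtained it as a limit of lattice polymer free energies. None of these limits is constant in space, so the hypothesis of Theorem \ref{thm:main} begins where those results stop.

The results that we know of above the critical window concern the decay of the partition function: local extinction \cite{CT,BCT}, the free energy \cite{BL,BN}, and fractional moments \cite{BTZ}. We use local extinction, together with \cite{Tsai}, in the proof of Lemma \ref{lem:second}.

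The closest work on the torus is that of Gu and Komorowski \cite{GK}, who proved a central limit theorem as $t\to\infty$ for a fixed noise. It gives no control when $t$ is fixed and $\eps\to0$. In one dimension, Dunlap, Gu and Komorowski \cite{DGK} found the order of the variance on a large torus by using the explicit Brownian stationary law. Our martingale \eqref{eq:N} is the one given by their Clark--Ocone approach. Scaling relations were proved for first passage percolation by Chatterjee \cite{Cha} and for polymers by Auffinger and Damron \cite{AD}, assuming that the exponents exist in a suitable sense. Our proof that $\sigma^2\le Cw^3$ follows their idea of comparing two disjoint tubes.

We make repeated use of a Gaussian convexity theorem of Chen \cite{Chen}, which was applied to two-dimensional polymers by Liu and Xie \cite{LX} and in \cite{CritKPZ}. The principle that the variance of a convex function controls its lower deviations is due to Paouris and Valettas \cite{PV}. Section \ref{sec:flat} develops a multiscale form of it.

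\subsection{Proof strategy}
The logarithm of $\int e^H$ is close to a linear drift plus a martingale $N$ of variance $\sigma^2t$, with an error of order $w$. The heart of the matter is to show that $w\le C\sigma^{2/3}$, so that this error is negligible.

To do so we lower the noise until the profile at a given final time has no high peaks. At time $\tau$ before the end, shear invariance makes the predicted profile semiconvex. It is therefore enough to keep the prediction from rising on a grid of mesh about $\sqrt{\tau w}$. Each grid point costs a bounded amount of entropy, and in two dimensions there are about $1/(\tau w)$ of them. By convexity, this change of measure lowers the free energy by at most a multiple of $\sigma\sqrt\tau\cdot(\tau w)^{-1/2}=\sigma w^{-1/2}$. Fractional moment bounds let us sum over dyadic $\tau$ without losing a logarithm. On the other hand, flattening two independent profiles lowers the logarithm of their inner product by about $w$. Hence $w\le C\sigma w^{-1/2}$.

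To reach the edge of the critical window, no error may depend on $\eps$ except through $\xi$. We achieve this by controlling the solution in a negative Sobolev norm.

\subsection{Organization of the paper}
Sections \ref{sec:she} and \ref{sec:gauss} fix the notation and list the Gaussian inequalities that we use. Section \ref{sec:prelim} contains preliminary estimates, and Section \ref{sec:flat} the flattening argument. Theorem \ref{thm:scaling} is proved in Section \ref{sec:scaling} and Theorem \ref{thm:main} in Section \ref{sec:clt}. Three proofs are postponed to Section \ref{sec:tech}.

\section{Reduction to the stochastic heat equation}\label{sec:she}

From now on, constants depend only on $\rho$ and $\beta_*$ unless a subscript says otherwise, and $\xi$ is smaller than a suitable constant. Note that $\eps\le\xi$. Rescaling time and height as in \cite[Section 2]{CD} gives the equality in law
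\begin{equation}\label{eq:rescale}
h^\eps(t,x)=\beta^{-1}\sqrt{D/(2\nu)}\,\bigl(H(2\nu t,x)-\E H(2\nu t,x)\bigr).
\end{equation}
We will prove Theorem \ref{thm:main} with $s_\eps=\sqrt D\,\sigma/\beta$.

\subsection{The Feynman--Kac formula}
The function $e^H$ solves the It\^o equation $\partial_tu=\frac12\Delta u+\beta u\dot W^\eps$. Its kernel $Z_{s,t}(x,y)$ from $(s,x)$ to $(t,y)$ is given by
\[
\int Z_{s,t}(x,y)g(y)\,\dif y=\mathbb E_{s,x}\bigl[g(X_t)\sE_{s,t}[X]\bigr],
\]
where $X$ is a Brownian motion started from $x$ at time $s$, and
\[
\sE_{s,t}[X]=\exp\Bigl\{\beta\int_s^t\!\!\int\rho^\eps(X_\tau-y)W(\dif\tau\,\dif y)-\tfrac12V(0)(t-s)\Bigr\}.
\]
We write $Z_t=Z_{0,t}$, and $fZ$ and $Zg$ for the left and right actions of a kernel. For a nonzero finite measure $f$, identified with its density when it has one, $\|f\|$ is the total mass and $\overline f=f/\|f\|$. Thus $e^{H(t,\cdot)}=1Z_t$. We put
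\[
\cZ_t=\|1Z_t\|,\qquad V[f]=\iint V(x-y)f(x)f(y)\,\dif x\,\dif y .
\]
The mass $\|fZ_t\|$ is a martingale, and It\^o's formula gives
\begin{equation}\label{eq:ito}
\frac{\dif}{\dif t}\E\log\|fZ_t\|=-\tfrac12\E V[\overline{fZ_t}]\le0 .
\end{equation}

The law of $Z_t$ is invariant under translations and under exchange of its two arguments (time reversal). The law of the noise is invariant under the \emph{shear} $(s,y)\mapsto(s,y+\phi(s))$, for any deterministic path $\phi$. For a random variable $Y$, let $\|Y\|_p$ be its $L^p$ norm and let
\[
\Psi_q(Y)=q^{-1}\log\E e^{qY},\qquad\Psi_0(Y)=\E Y .
\]
This is nondecreasing in $q$. Its conditional version is written $\Psi_q(Y\mid\F)$.

\begin{lem}\label{lem:shear}
Let $0<r\le t\le1$ and $0\le q\le1$. Let $\psi(x)=\Psi_q(\log P_r(fZ_{t-r})(x))$, and let $x_*$ be a maximizer of $\psi$. Then
\begin{align}
\psi(x)&\ge\psi(x_*)-|x-x_*|^2/(2t),\label{eq:semi}\\
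\psi(x_*)&\le\Psi_q(\log\|fZ_{t-r}\|)+\log(1/t)+1 .\label{eq:point}
\end{align}
\end{lem}

\begin{proof}
Lift $f$ to $\R^2$. Then $P_r(fZ_{t-r})(x)=(2\pi t)^{-1}\int_{\R^2}e^{-|x-y|^2/2t}z(y,x)f(\dif y)$, where $z(y,x)$ is the average of $\sE_{0,t-r}$ over Brownian bridges from $(0,y)$ to $(t,x)$. By shear invariance, $z(\cdot,x)$ has the law of $z(\cdot,0)$. After this replacement, the logarithm of the integral plus $|x|^2/2t$ is convex in $x$. By H\"older's inequality, so is $\psi(x)+|x|^2/2t$. This gives \eqref{eq:semi}. In particular $\psi\ge\psi(x_*)-1$ on a square of area $t$. Averaging over this square and using Jensen's inequality gives \eqref{eq:point}.
\end{proof}

\subsection{The stationary martingale}
By \cite{GK}, the Markov process $\overline{fZ_t}$ has a unique invariant law $\pi$. It is carried by positive continuous densities, and the supremum norms of the density and of its reciprocal have all moments. By uniqueness, $\pi$ is translation invariant. Let $\mu$ and $g$ have law $\pi$ and be independent of each other and of $W$. Then $\E\log\|\mu Z_t\|=\gamma t$ for a constant $\gamma<0$. Define
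\[
\Phi(f)=\E\log\langle f,g\rangle .
\]
Since $\E g(x)=1$, Jensen's inequality gives
\begin{equation}\label{eq:trivial}
\log\|f\|+\E\log\mu(0)\le\Phi(f)\le\log\|f\| .
\end{equation}
By time reversal, $\overline{Z_{s,t}g}$ has law $\pi$ and $\E\log\|Z_{s,t}g\|=\gamma(t-s)$. Hence $\Phi(fZ_t)-\gamma t$ is a martingale for every $f$. For the stationary solution, the Clark--Ocone formula gives
\begin{equation}\label{eq:N}
N_t:=\Phi(\mu Z_t)-\Phi(\mu)-\gamma t=\int_0^t\!\!\int\mathscr K(\mu Z_s)(y)\,W(\dif s\,\dif y),
\end{equation}
where $\mathscr K(f)=\beta\rho^\eps*\E[fg/\langle f,g\rangle]$. So $N$ is a continuous martingale with stationary increments. For fixed $\eps$, the comparison $\mu/\max\mu\le1\le\mu/\min\mu$ shows that $H(t,x)-\gamma t-N_t$ and $\log\cZ_t-\gamma t-N_t$ are bounded in $L^2$ uniformly in $t$. Therefore $\sigma^2$ exists and $\E N_t^2=\sigma^2t$.

\section{Gaussian inequalities}\label{sec:gauss}

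A \emph{free energy} is a random variable $\log\int\sE_{s,t}[X]\,m(\dif X)$, where $m$ is a deterministic finite measure on paths, or an average of such variables over $m$. This covers what is obtained by conditioning on, or averaging over, $\mu$, $g$ and the noise outside $[s,t]$. Projecting the noise onto finitely many coordinates shows that a free energy is an $L^2$ limit of uniformly Lipschitz convex functions of Gaussian vectors. Its Malliavin derivative is nonnegative. The following results therefore apply.

\begin{enumerate}
\item[(G1)] (Chen \cite[Theorem 1]{Chen}.) If $Y$ is a free energy, then $q\mapsto\Psi_q(Y)$ is convex on $\R$.
\item[(G2)] (Kwapie\'n \cite{Kw}.) If $Y$ is a free energy, then $\PP(Y\le\E Y)\ge\frac12$.
\item[(G3)] (Pitt \cite{Pitt}.) Random variables with nonnegative Malliavin derivatives are associated: increasing functions of them are nonnegatively correlated. In this form the statement also follows directly from the Clark--Ocone formula.
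\item[(G4)] (Kahane \cite{Kah}.) For $0<q<1$, the moment $\E(\int\sE_{s,t}\,\dif m)^q$ does not increase when the spatial covariance of the noise is increased pointwise.
\end{enumerate}

The derivative of $\Psi_q(Y)$ at $q=0$ is $\frac12\Var Y$. So (G1) gives, for a free energy $Y$ and $q>0$,
\begin{align}
\Var Y&\le2q^{-1}\bigl(\Psi_q(Y)-\E Y\bigr),\label{eq:var}\\
\E Y&\ge\log\E e^Y-\tfrac12\log\bigl(1+\Var(e^Y)/(\E e^Y)^2\bigr),\label{eq:lower}\\
\Psi_{-q}(Y)&\ge2\E Y-\Psi_q(Y).\label{eq:neg}
\end{align}
By \eqref{eq:neg}, $\|Y-\E Y\|_4\le C(\Psi_q(Y)-\E Y+1/q)$. We also use the elementary bound
\begin{equation}\label{eq:U}
\E|\log U|\le2-\E\log U\qquad\text{if $U>0$ and $\E U=1$.}
\end{equation}

\section{Preliminary estimates}\label{sec:prelim}

\subsection{Second moments and regularity}
We measure the irregularity of $f$ by
\[
\sR(f)=\frac1{\|f\|^2}\sum_{k\in\mathbf Z^2}\frac{|\widehat f(k)|^2}{1+|k|},\qquad\sD(f)=\log\bigl(1+\xi^8\sR(f)\bigr).
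\]
The next lemma is proved in Section \ref{sec:tech}.

\begin{lem}\label{lem:second}
If $\|f\|=1$ and $t\le c\xi^2$, then $\Var\|fZ_t\|\le C\sqrt t\,\sR(f)$. For all $t$, we have $\E\cZ_t^2\le e^{Ct/\xi^2}$. Moreover,
\[
c\xi^{-2}\le|\gamma|\le C\xi^{-2}\qquad\text{and}\qquad\sigma^2\le C\xi^{-2}.
\]
\end{lem}

\begin{lem}\label{lem:fourier}
We have $\E|\widehat\mu(k)|^2\le|\gamma|/|k|^2$ for $k\ne0$. For any $f$ and any $s\le t\le s+1$,
\begin{equation}\label{eq:fourier}
\int_s^t\E\sR(fZ_\tau)\,\dif\tau\le C\bigl(1+\E\log\|fZ_s\|-\E\log\|fZ_t\|\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $a_k(\tau)\le1$ be the squared modulus of the $k$th Fourier coefficient of $\overline{fZ_\tau}$. By It\^o's formula and $V\ge0$, its drift is at most $-4\pi^2|k|^2a_k+8V[\overline{fZ_\tau}]$. Hence, by \eqref{eq:ito},
\[
4\pi^2|k|^2\int_s^t\E a_k(\tau)\,\dif\tau\le\E a_k(s)-\E a_k(t)+16\bigl(\E\log\|fZ_s\|-\E\log\|fZ_t\|\bigr).
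\]
Take $f=\mu$ for the first claim, and sum over $k$ for the second.
\end{proof}

In particular $\E e^{\sD(\mu)}\le1+\xi^3$.

\subsection{The martingale and the total mass}
Define
\[
L_r=-\log P_r\mu(0),\qquad A=1+\E L_{r_0},\qquad A_r=A+\log(1/r),\qquad S=A+\sigma^{2/3}.
\]
By Jensen's inequality, $\E L_r$ is nonnegative and nonincreasing in $r$. Since $1\le\max P_{r_0}\mu\le C/r_0$,
\begin{equation}\label{eq:wA}
|w-A|\le C\log(1/\xi).
\end{equation}
The lower bound in \eqref{eq:trivial} involves the unsmoothed density, so it is too weak near the critical window. The following replacement is proved in Section \ref{sec:tech}.

\begin{lem}\label{lem:uv}
For all $f$ and all $r\le r_0$,
\[
\Phi(f)\ge\log\|f\|-\E L_r-\tfrac12\E\log\bigl(1+r^{1/8}e^{2L_r}\bigr)-\sD(f).
\]
\end{lem}

Taking $r=r_0$ and using $\E(L_{r_0})_+\le A$, we obtain
\begin{equation}\label{eq:Phi}
\log\|f\|-2A-\sD(f)\le\Phi(f)\le\log\|f\| .
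\end{equation}

\begin{lem}\label{lem:compare}
For every $f$, including point masses, every $r\le r_0$ and every $t\ge r$,
\begin{equation}\label{eq:reg}
0\le\E\log\|fZ_t\|-\Phi(f)-\gamma t\le CA_r .
\end{equation}
If $\|f\|=1$ and $\sD(f)\le1$, then for all $t\ge0$,
\begin{equation}\label{eq:compare}
\E\bigl|\log\|fZ_t\|-\gamma t-N_t\bigr|\le CA_{r_0}.
\end{equation}
\end{lem}

\begin{proof}
The middle term of \eqref{eq:reg} equals $d(t)=\E[\log\|fZ_t\|-\Phi(fZ_t)]$. By \eqref{eq:trivial} it is nonnegative, and bounded for fixed $\eps$. Let $h\le\min(r_0,t)$. By \eqref{eq:ito}, $d(t)\le d(s)+1$ for all $s\in[t-h,t]$. By \eqref{eq:fourier}, one such $s$ has $\E\sR(fZ_s)\le C(1+d(t-h))/h$. Then \eqref{eq:Phi} and Jensen's inequality give
\[
d(t)\le CA_h+\log(1+d(t-h))\le CA_h+\tfrac12d(t-h).
\]
Iterating with $h=r/2,r/4,\dots$ proves \eqref{eq:reg}. Since $\Phi(1)=0$ and $\E\log\cZ_t\le0$, it follows that
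\begin{equation}\label{eq:flatmean}
\gamma t\le\E\log\cZ_t\le\gamma t+CA_{r_0}\qquad\text{for all }t\ge0 .
\end{equation}

If $\|f\|=1$, then $\|fZ_t\|/\cZ_t$ has mean one by translation invariance. Its logarithm has mean at least $\Phi(f)-CA_{r_0}$. By \eqref{eq:U} and \eqref{eq:Phi}, both $\log\|fZ_t\|$ and $\log\|\mu Z_t\|$ are therefore within $CA_{r_0}$ of $\log\cZ_t$ in $L^1$. Finally, $\log\|\mu Z_t\|-\gamma t-N_t=\Phi(\mu)-\Phi(\overline{\mu Z_t})$ has $L^1$ norm at most $CA$.
\end{proof}

\subsection{Fractional moments}
The stopping argument in the next proof is of the kind used by Junk \cite{Junk} in weak disorder.

\begin{prop}\label{prop:moments}
We have $\log(1/\xi)\le CS$. There is a constant $c_0\in(0,1)$ such that for all $f$, all $t\ge0$ and all $0<q\le c_0$,
\begin{equation}\label{eq:moments}
\Psi_q(\log\|fZ_t\|)\le\log\|f\|+\gamma t+CS\bigl(1+tS\,2^{qS/c_0}\bigr).
\end{equation}
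\end{prop}

\begin{proof}
Let $M_t=\E[N_t\mid W]$. This is a martingale with $\E M_t^2\le\sigma^2t$. Since $\Phi(\mu)\le0$ and $\E[\log\|\mu Z_t\|\mid W]=\Phi(Z_t1)$, two applications of \eqref{eq:Phi} give
\begin{equation}\label{eq:ZM}
\log\cZ_t-\gamma t\le M_t+4A+D_t,\qquad D_t:=\sD(Z_t1)+\E[\sD(\mu Z_t)\mid W]\ge0 .
\end{equation}
By \eqref{eq:fourier}, \eqref{eq:flatmean} and time reversal, $\int_0^1\E\sR(Z_t1)\,\dif t\le C\xi^{-2}$. So every subinterval of $[0,1]$ of length $\xi^2$ contains a time $t$ with $\E\sR(Z_t1)\le C\xi^{-4}$. We call such times \emph{good}. At a good time, $\E e^{D_t/2}\le1+\xi^3$.

For the first claim we may assume $A\le\log(1/\xi)$. Choose a good time with $4A+3\le|\gamma|t\le4A+C$. Lemma \ref{lem:second} and the Paley--Zygmund inequality give $\PP(\cZ_t\ge\frac12)\ge e^{-CA}$. On this event $M_t+D_t\ge2$. Hence
\[
e^{-CA}\le\sigma^2t+2\xi^3\le CA(1+\sigma^2)\xi^2,
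\]
which implies $\log(1/\xi)\le CS$.

Next let $0\le j\le S$ be an integer, $t_*=2^{-j}/S$ and $x=C_1S$. Let $\tau$ be the first time $s$ at which $\log\cZ_s-\gamma s=x$. Cut $[0,t_*]$ at good times into at most $2\xi^{-2}$ pieces of length at most $2\xi^2$. We apply \eqref{eq:ZM} at the cut points, Doob's inequality to $M$, and the maximal inequality to the positive martingale $\cZ$ on each piece. Since $\sigma^2\le S^3$ and $\xi^{-2}\le e^{CS}$, for $C_1$ large we get
\[
\PP(\tau\le t_*)\le16\sigma^2t_*/x^2+C\xi^{-2}e^{-x/8}\le2^{-j-2}.
\]
For $q\le1$, translation invariance and concavity give
\begin{equation}\label{eq:concave}
\E\|fZ_s\|^q\le\|f\|^q\,\E\cZ_s^q .
\end{equation}
Take $q$ with $e^{qx}=2^{j+1}$, and let $m=\sup_{s\le t_*}\E(e^{-\gamma s}\cZ_s)^q<\infty$. The strong Markov property at $\tau$ and \eqref{eq:concave} give $m\le e^{qx}(1+2^{-j-2}m)$. Hence $m\le2^{j+2}\le e^{2qx}$. Using \eqref{eq:concave} on consecutive intervals, we conclude that for all $t$,
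\[
\Psi_q(\log\|fZ_t\|)\le\log\|f\|+\gamma t+2x\lceil t/t_*\rceil .
\]
The same bound holds for smaller $q$. This gives \eqref{eq:moments} with $c_0=(\log2)/C_1$ and $j=\lfloor qS/c_0\rfloor$.
\end{proof}

In particular, $S$ is large when $\xi$ is small. Now take $q=c_0/S$ and $t\le1/S$. Given $\mu$, the variable $N_t$ is a centered free energy, and $N_t\le\log\|\mu Z_t\|-\gamma t+2A+\sD(\mu)$. So \eqref{eq:moments} and \eqref{eq:neg} give
\begin{equation}\label{eq:N4}
\|N_t\|_4\le CS\qquad(t\le1/S).
\end{equation}
In the same way, if $\|f\|=1$ and $\sD(f)\le1$, then
\begin{equation}\label{eq:twosided}
\E\bigl(e^{-\gamma t}\|fZ_t\|\bigr)^{\pm c_0/S}\le C\qquad(t\le1/S).
\end{equation}
The following consequence is proved in Section \ref{sec:tech}.

\begin{lem}\label{lem:tube}
Let $\|f\|=1$, $\sD(f)\le1$ and $t\le1/S$. Let $\zeta^\ell$ be the contribution to $\|fZ_t\|$ of the paths that stay within distance $\ell$ of their starting point. Then
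\[
\PP\bigl(\zeta^\ell<\tfrac12\|fZ_t\|\bigr)\le Ce^{-c\ell^2/(tS)} .
\]
\end{lem}

\section{Flattening bound}\label{sec:flat}

In this section we prove that $S\le C\sigma^{2/3}$. Fix a power of two $\delta\le\frac14$, and let $\xi$ be small enough that $\delta S\ge1$. Put
\[
T=\frac1{\delta S},\qquad T_j=2^{-j}T,\qquad t_j=T-T_j,\qquad r=\frac{2^{-\lfloor S^{5/4}\rfloor}}S .
\]
The number $r$ does not depend on $\delta$, and $r\le r_0$ by Proposition \ref{prop:moments}. Define $J$ by $T_J=r$, so that $J\le2S^{5/4}$. Let $u(t)=\mu Z_t$, and let $\F_j$ be generated by $\mu$ and the noise up to time $t_j$. The final profile and its successive predictions are
\[
Y_J(x)=\log P_ru(t_J)(x)-\gamma t_J,\qquad Y_j(x)=\E[Y_J(x)\mid\F_j].
\]
Note that $\E Y_J(x)=-\E L_r$.

\subsection{The change of measure}

\begin{prop}\label{prop:flat}
There are a deterministic $\kappa\in[1-7\delta^2,1]$ and a probability measure $\Q$ with bounded density $\prod_{j<J}f_j$ with respect to $\PP$, where $f_j$ is $\F_{j+1}$-measurable and $\E[f_j\mid\F_j]=1$, such that
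\begin{align}
\E_\Q\bigl[\max Y_J\bigm|\mu\bigr]&\le\kappa\min Y_0+C\delta S,\label{eq:flat}\\
\E_\Q[\log f_j\mid\mu]&\le2^je_j .\label{eq:entropy}
\end{align}
Here the $e_j$ are deterministic and $\sum_j\sqrt{e_j}\le C_\delta$.
\end{prop}

\begin{proof}
Group the indices $j<J$ into blocks $n-1\le j\le2n-2$, with $n=1,2,4,\dots$. For the block $n$, put
\[
\eta=\delta^2n^{-1/4},\qquad q=c_0\min(n/S,1).
\]
For $j$ in this block, define the cap
\[
a_j=\max_x\Psi_{\eta q}(Y_J(x)\mid\F_{n-1})+\eta S+(j-n+1)\frac{\eta S}n .
\]
Let $\mathcal G_j$ be a square grid in $\T^2$ with mesh at most $(T_{j+1}\eta S/n)^{1/2}$ and with at most $C2^jn^{5/4}/\delta$ points. Set
\[
\Omega_j=\{Y_{j+1}(x)\le a_j\text{ for all }x\in\mathcal G_j\},\qquad f_j=\frac{\mathbf 1_{\Omega_j}}{\PP(\Omega_j\mid\F_j)}
\]
on the event $\{\max Y_j\le a_j\}$, and $f_j=1$ otherwise.

At the start of a block, $\max Y_{n-1}\le a_{n-1}$ because $\Psi_0\le\Psi_{\eta q}$. On $\Omega_j$, inequality \eqref{eq:semi} gives $\max Y_{j+1}\le a_j+\eta S/n$. By induction, $\max Y_j\le a_j$ holds $\Q$-almost surely for all $j<J$. On this event, (G2) gives
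\[
p_j(x):=\PP(Y_{j+1}(x)>a_j\mid\F_j)\le\tfrac12,
\]
and then (G3) gives
\begin{equation}\label{eq:fkg}
\PP(\Omega_j\mid\F_j)\ge\prod_{x\in\mathcal G_j}(1-p_j(x))\ge\exp\Bigl(-2\sum_{x\in\mathcal G_j}p_j(x)\Bigr).
\end{equation}
So $\Q$ is well defined and has a bounded density.

Given $\F_j$, the event $\Omega_j$ is decreasing in the noise. By (G3), if $F$ has a nonnegative Malliavin derivative, then
\begin{equation}\label{eq:super}
j\mapsto\E[F\mid\F_j]\quad\text{is a supermartingale under }\Q .
\end{equation}
By the Markov and Jensen inequalities, $p_j(x)\le e^{-\eta qa_{n-1}}\E[e^{\eta qY_J(x)}\mid\F_j]$. So \eqref{eq:super} and the definition of $a_{n-1}$ yield
\[
\E_\Q[p_j(x)\mid\F_{n-1}]\le e^{-\eta^2qS}\le\exp(-c\delta^4n^{3/10}),
\]
where we used $n\le2S^{5/4}$. Together with \eqref{eq:fkg}, this proves \eqref{eq:entropy} with
\[
e_j=C\delta^{-1}n^{5/4}\exp(-c\delta^4n^{3/10}).
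\]

It remains to prove \eqref{eq:flat}. Let $\Lambda_j=\log\|u(t_j)\|-\gamma t_j$. We have $T_{n-1}S2^{qS/c_0}\le2/\delta$. So \eqref{eq:point} and \eqref{eq:moments} give
\begin{equation}\label{eq:capbound}
\max_x\Psi_q(Y_J(x)\mid\F_{n-1})\le\Lambda_{n-1}+CS/\delta+n .
\end{equation}
By (G1), $\Psi_{\eta q}\le(1-\eta)\Psi_0+\eta\Psi_q$. Hence, $\Q$-almost surely,
\[
\max Y_{\min(2n-1,J)}\le a_{n-1}+\eta S\le(1-\eta)\max Y_{n-1}+\eta\bigl(\Lambda_{n-1}+CS/\delta+n\bigr).
\]
Applying \eqref{eq:super} to $F=e^{c_0\Lambda_{n-1}/S}$ and using \eqref{eq:moments}, we get $\E_\Q[\Lambda_{n-1}\mid\mu]\le CS/\delta$. Summing over the blocks gives $\sum\eta\le7\delta^2$ and $\sum\eta n\le C\delta^2S$. Therefore, with $\kappa=\prod(1-\eta)$,
\[
\E_\Q[\max Y_J\mid\mu]\le\kappa\max Y_0+C\delta S .
\]
Finally, $\max Y_0\le\min Y_0+\delta S$ by \eqref{eq:semi}.
\end{proof}

\subsection{The cost of flattening}
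We use F\"ollmer's representation of relative entropy; see \cite{Lehec}. It provides an adapted $L^2(\T^2)$-valued process $b$, vanishing after time $t_J$, such that $\widetilde W=W-\int_0^\cdot b_s\,\dif s$ is a cylindrical Wiener process under $\Q$, in the filtration of $(\mu,W)$, and
\[
\E_\Q\Bigl[\int_{t_j}^{t_{j+1}}\|b_s\|_{L^2}^2\,\dif s\Bigm|\mu\Bigr]=2\E_\Q[\log f_j\mid\mu].
\]
Let $\widetilde Z$ be the kernel driven by $\widetilde W$, and let $\widetilde u(t)=\mu\widetilde Z_t$. Under $\Q$, $\widetilde u$ is an ordinary stationary solution and $u$ is its flattened version.

\begin{lem}\label{lem:cost}
Let $g$ have law $\pi$ and be independent of $(\mu,W)$ under $\Q$. Let $m=\widetilde u(T)g/\langle\widetilde u(T),g\rangle$. Then
\[
\E_\Q\Bigl[\int m\log\frac{\widetilde u(T)}{u(T)}\Bigm|\mu\Bigr]\le\mathcal C(\mu),\qquad\text{where }\ \|\mathcal C(\mu)\|_2\le C_\delta\,\sigma S^{-1/2}.
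\]
\end{lem}

\begin{proof}
The ratio $u(T,x)/\widetilde u(T,x)$ is the average of $\exp\{\beta\int_0^T(\rho^\eps*b_s)(X_s)\,\dif s\}$ under the polymer measure in the noise $\widetilde W$ with endpoint $x$. Apply Jensen's inequality, and then average $x$ with respect to $m$. This gives
\[
\int m\log\frac{\widetilde u(T)}{u(T)}\le-\int_0^T\langle\beta\rho^\eps*m_s,b_s\rangle\,\dif s,
\]
where $m_s$ is the probability density proportional to the product $\widetilde u(s)\cdot\widetilde Z_{s,T}g$. The normalization of $\widetilde Z_{s,T}g$ has law $\pi$ and is independent of the past at time $s$. So the conditional mean of $\beta\rho^\eps*m_s$ given that past is $\mathscr K(\widetilde u(s))$. By Cauchy--Schwarz, \eqref{eq:N} and \eqref{eq:entropy}, we may take
\[
\mathcal C(\mu)=\sum_{j<J}\Bigl(2^{j+1}e_j\,\E\bigl[(N_{t_{j+1}}-N_{t_j})^2\bigm|\mu\bigr]\Bigr)^{1/2}.
\]
Its $L^2$ norm is at most $\sigma\sqrt T\sum_j\sqrt{e_j}$.
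\end{proof}

\begin{prop}\label{prop:key}
We have $S\le C\sigma^{2/3}$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:UI}
\|(L_r)_+\|_2\le CS .
\end{equation}
Take $\delta=\frac14$, so that $\kappa\ge\frac12$. By Jensen's inequality,
\[
\log\langle\widetilde u(T),g\rangle\le\log\langle u(T),g\rangle+\int m\log\frac{\widetilde u(T)}{u(T)} .
\]
The noise after time $t_J$ is unchanged under $\Q$, so
\begin{equation}\label{eq:last}
\E_\Q[u(T,x)\mid\F_J]=\exp\bigl(\gamma t_J+Y_J(x)\bigr).
\end{equation}
Take expectations given $\mu$ and use \eqref{eq:flat}, Lemma \ref{lem:cost} and $|\gamma|r\le1$. We obtain
\[
\Phi(\mu)\le\kappa Y_0(0)+CS+\mathcal C(\mu).
\]
Since $\sigma\le S^{3/2}$, this and \eqref{eq:Phi} give $\|(Y_0(0))_-\|_2\le CS$. By \eqref{eq:capbound} with $n=1$, we have $\Psi_{c_0/S}(Y_J(0)\mid\mu)\le CS$. So \eqref{eq:var} gives $\E\Var(Y_J(0)\mid\mu)\le CS^2$, and hence $\|(Y_J(0))_-\|_2\le CS$. By stationarity, $L_r$ has the law of $\log\|u(t_J)\|-\gamma t_J-Y_J(0)$. Now \eqref{eq:UI} follows from \eqref{eq:moments}.

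Because $\log(1/r)\ge cS^{5/4}$, \eqref{eq:UI} implies
\[
\tfrac12\E\log\bigl(1+r^{1/8}e^{2L_r}\bigr)\le1+\E\bigl(L_r-cS^{5/4}\bigr)_+\le CS^{3/4}.
\]
Lemma \ref{lem:uv} therefore gives
\begin{equation}\label{eq:onecopy}
\E\Phi(\mu)\ge-\E L_r-CS^{3/4}.
\end{equation}

Now let $\delta\le\frac18$. Take two independent copies $(u_i,\widetilde u_i)$, $i=1,2$, of the pair $(u(T),\widetilde u(T))$ under $\Q$. With $m=\widetilde u_1\widetilde u_2/\langle\widetilde u_1,\widetilde u_2\rangle$, Jensen's inequality gives
\[
\log\langle\widetilde u_1,\widetilde u_2\rangle\le\log\langle u_1,u_2\rangle+\sum_{i=1}^2\int m\log\frac{\widetilde u_i}{u_i}.
\]
The left side has mean $\E\Phi(\mu)+2\gamma T$. By \eqref{eq:last} and \eqref{eq:flat}, the first term on the right has mean at most $2\gamma t_J-2\kappa\E L_r+C\delta S$. Lemma \ref{lem:cost} applies to each remaining term, with $g$ the normalization of the other copy of $\widetilde u$. Thus
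\[
\E\Phi(\mu)\le-2\kappa\,\E L_r+C\delta S+C_\delta\,\sigma S^{-1/2}.
\]
Compare this with \eqref{eq:onecopy}. Since $2\kappa-1\ge\frac12$, $\E L_r\ge A-1$ and $S\ge\sigma^{2/3}$, we get
\[
A\le C\delta S+CS^{3/4}+C_\delta\,\sigma^{2/3}.
\]
Choose $\delta$ small and then $\xi$ small, so that the first two terms add up to at most $S/2$. As $S=A+\sigma^{2/3}$, the proposition follows.
\end{proof}

\section{Proof of the scaling relation}\label{sec:scaling}

\begin{prop}\label{prop:growth}
There is a constant $\chi>0$ such that $S\ge c\,\xi^{-\chi}$.
\end{prop}

\begin{proof}
Let $n$ be an integer. Use primes for the model with parameters $(n\eps,\beta)$, whose correlation length is $n\xi$. It suffices to find $n$ such that $S\ge2S'$ whenever $n\xi$ is smaller than a suitable constant. Suppose that $S\le2S'$.

Diffusive scaling leaves $\beta$ unchanged in two dimensions. So the primed model at time $n^2t$ is equivalent to the model $(\eps,\beta)$ at time $t$, driven by a white noise of period $1/n$. Let $Z^\circ$ be the kernel for this periodic noise.

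Let $f$ be the uniform density on a disc of radius $\ell=1/(8n)$, so that $\sD(f)\le1$. Let $t=a/(n^2S')$, where $a$ is a small constant. By Lemma \ref{lem:tube} and \eqref{eq:twosided}, we have $\log\zeta^\ell\ge\gamma t-CS'$ with probability at least $\frac34$. The variable $\zeta^\ell$ uses only the noise in a disc of diameter less than $1/n$. It therefore has the same law for the noise of period $1/n$, and there it is at most $\|fZ^\circ_t\|$. By \eqref{eq:moments}, $\log\|fZ_t^\circ\|\le n^2\gamma't+CS'$ with probability at least $\frac34$. It follows that
\begin{equation}\label{eq:finitesize}
\gamma-n^2\gamma'\le Cn^2S'^2 .
\end{equation}

Next take $f=\mu'(n\,\cdot)$ and $q\le c_0$. The noise of period $1/n$ has the larger covariance. So (G4), \eqref{eq:trivial} and \eqref{eq:var} give
\[
\Psi_q(\log\|fZ_t\|\mid\mu')\ge\Psi_q(\log\|fZ_t^\circ\|\mid\mu')\ge\Phi'(\mu')+n^2\gamma't+\tfrac q2\E\bigl[(N'_{n^2t})^2\bigm|\mu'\bigr].
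\]
Bound the left side by \eqref{eq:moments}, take expectations, divide by $t$ and let $t\to\infty$. This gives
\[
n^2\bigl(\gamma'+\tfrac q2\sigma'^2\bigr)\le\gamma+CS^2\,2^{qS/c_0}.
\]
Put $q=K/S'$. By \eqref{eq:finitesize} and Proposition \ref{prop:key} for the primed model,
\[
n^2(cK-C)\le C\,4^{K/c_0}.
\]
Fix $K$ with $cK-C\ge1$. The requirement $q\le c_0$ holds when $n\xi$ is small. For $n$ larger than a constant we have a contradiction.
\end{proof}

\begin{prop}\label{prop:upper}
We have $S\le CA_{r_0}$.
\end{prop}

\begin{proof}
Let $t=a/S$ with $a\le1$, and let $v=\E|N_t|$. By Proposition \ref{prop:key}, $caS^2\le\E N_t^2\le aS^2$. H\"older's inequality and \eqref{eq:N4} then give $v\ge ca^{3/2}S$. Since $\E(N_t)_\pm=v/2$, the Paley--Zygmund inequality gives $\PP(\pm N_t\ge v/4)\ge ca^2$ for both signs.

Let $\ell=\frac1{16}$. Let $f_1,f_2$ be the uniform densities on the discs of radius $\ell$ about $(0,0)$ and $(\frac12,0)$. Let $\zeta_i^\ell$ be as in Lemma \ref{lem:tube} for $f_i$, and put $F_i=\log\zeta_i^\ell-\gamma t$. These two variables are independent. By Lemma \ref{lem:tube} and \eqref{eq:compare},
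\[
p:=\max_i\PP\bigl(|F_i-N_t|\ge v/8\bigr)\le Ce^{-c/a}+\frac{CA_{r_0}}{a^{3/2}S}.
\]
On the other hand,
\[
(ca^2-p)_+^2\le\PP\bigl(F_1>v/8,\ F_2<-v/8\bigr)\le2p,
\]
so $p\ge c'a^4$. Taking $a$ to be a small constant completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
By Proposition \ref{prop:growth}, $\log(1/\xi)=o(S)$ as $\xi\to0$. Proposition \ref{prop:upper} and \eqref{eq:wA} then give $w\asymp A\asymp S$. Proposition \ref{prop:key} gives $S\asymp\sigma^{2/3}$. The bounds on $w$ follow from Proposition \ref{prop:growth} and Lemma \ref{lem:second}.
\end{proof}

\section{Convergence to Brownian motion}\label{sec:clt}

Near the critical window, $H(t,x)$ need not be close to $N_t$ at a single point. The next proposition shows that it is close after averaging in space.

\begin{prop}\label{prop:field}
For all $t\ge r_0$ and all measurable $\varphi$ with $|\varphi|\le1$,
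\[
\E\Bigl|\int\varphi(x)\bigl(H(t,x)-\E H(t,x)-N_t\bigr)\,\dif x\Bigr|\le CS .
\]
\end{prop}

\begin{proof}
For $r\le r_0$, let $H_r(x)$ be the conditional expectation of $H(t,x)$ given the noise up to time $t-r$. Let $g_r=Z_{t-r,t}(\cdot,x)$. By time reversal, $g_r$ is the solution at time $r$ started from a point mass at $x$. We have
\[
H(t,x)=\log\cZ_{t-r}+\log\|g_r\|+\log U_r,\qquad U_r=\langle\overline{1Z_{t-r}},\overline{g_r}\rangle .
\]
By independence and translation invariance, $\E U_r=1$. Since $H(t,x)=\log\|Z_t(\cdot,x)\|$, the bounds \eqref{eq:reg} and \eqref{eq:flatmean} give $\E\log U_r\ge-CA_r$. Also, for $r'\le r$, the ratio $\|g_r\|/\|g_{r'}\|$ has mean one. So \eqref{eq:U} and \eqref{eq:reg} give
\begin{equation}\label{eq:Ur}
\E|\log U_r|\le CA_r,\qquad\E\Bigl|\log\frac{\|g_r\|}{\|g_{r'}\|}\Bigr|\le CA_{r'} .
\end{equation}
The variable $\|g_{r_0}\|$ is independent of the noise before time $t-r_0$. Hence \eqref{eq:Ur}, \eqref{eq:compare} and $\sigma^2r_0\le1$ give
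\[
\E|H_{r_0}(x)-\E H(t,x)-N_t|\le CA_{r_0}\le CS .
\]
As $H_r\to H(t,\cdot)$ in $L^1$ when $r\to0$, it is enough to prove that
\begin{equation}\label{eq:slab}
\E\Bigl|\int\varphi\,(H_r-H_{2r})\Bigr|\le CA_r\,r^{1/4}\qquad(2r\le r_0)
\end{equation}
and to sum over $r=r_0/2,r_0/4,\dots$.

Let $\mathcal O$ be generated by the noise outside the time interval $I=[t-2r,t-r]$. Put
\[
G(x)=\log\langle\overline{1Z_{t-2r}},Z_{t-2r,t-r}\,\overline{g_r}\rangle,\qquad F(x)=G(x)-\E[G(x)\mid\mathcal O].
\]
The difference $H(t,x)-G(x)$ is $\mathcal O$-measurable. So $H_r-H_{2r}$ is the conditional expectation of $F$ given the noise up to time $t-r$, and it suffices to bound $\E|\int\varphi F|$. If $r<\eps^4$, the Gaussian Poincar\'e inequality gives $\E F(x)^2\le V(0)r\le C\sqrt r$, which is enough. Assume that $r\ge\eps^4$.

We have $G=\log U_r+\log(\cZ_{t-r}/\cZ_{t-2r})$. So $\E|G|\le CA_r$ by \eqref{eq:Ur}, \eqref{eq:flatmean} and \eqref{eq:U}. Also $\E[e^G\mid\mathcal O]\le C/r$. Hence \eqref{eq:var} with $q=1$ gives
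\begin{equation}\label{eq:F2}
\E F(x)^2\le CA_r .
\end{equation}

We now show that $F(x)$ is almost local. Let $r_k=2^{-k}r$ for $k\ge0$. Consider the paths ending at $(t,x)$ that oscillate by more than $r_k^{1/4}$ during $[t-2r_k,t-r_k]$. Let $V_k$ be their contribution to $\langle\overline{1Z_{t-2r}},g_{2r}\rangle/\|g_{r_k}\|$. Averaging over the noise before time $t-r_k$ leaves only a Brownian probability, so $\E V_k\le Ce^{-c/\sqrt{r_k}}$. The fraction of $e^G$ carried by these paths is
\[
p_k=V_ke^{\Theta_k},\qquad\Theta_k=\log\frac{\|g_{r_k}\|}{\|g_r\|}-G .
\]
By \eqref{eq:Ur}, $\E|\Theta_k|\le CA_{r_k}$. Markov's inequality for $V_k$ and $\Theta_k$ gives $\PP(p_k>r_k)\le CA_{r_k}\sqrt{r_k}$. Summing over $k$, we find that outside an event of probability $CA_r\sqrt r$, all but a fraction $2r$ of $e^{G(x)}$ comes from paths that stay within distance $7r^{1/4}$ of $x$ during $[t-2r,t]$.

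Let $G'(x)$ be obtained from $G(x)$ by resampling the noise during $I$ outside the ball of radius $8r^{1/4}$ about $x$. The paths just described contribute equally to $e^G$ and $e^{G'}$. So $|G-G'|\le Cr$ outside an event of probability $CA_r\sqrt r$. By \eqref{eq:F2}, $\E(G-G')^2\le CA_r$. Cauchy--Schwarz now gives $\E|G-G'|\le CA_rr^{1/4}$.

Let $F^*(x)$ be the conditional expectation of $F(x)$ given $\mathcal O$ and the noise in that ball. Then $\E|F(x)-F^*(x)|\le CA_rr^{1/4}$. When $|x-y|>16r^{1/4}$, the variables $F^*(x)$ and $F^*(y)$ are centered and independent given $\mathcal O$. So \eqref{eq:F2} gives $\E|\int\varphi F^*|^2\le CA_r\sqrt r$. This proves \eqref{eq:slab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\xi\to0$. We have shown that $S\to\infty$ and $\sigma\asymp S^{3/2}$. By \eqref{eq:N4}, stationarity and Burkholder's inequality,
\[
\Bigl\|\sup_{s\le t}|N_s|\Bigr\|_4\le C\sigma\sqrt{t+1/S}.
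\]
Since $N$ is continuous with stationary increments, the processes $N/\sigma$ are tight in $C[0,\infty)$. By \eqref{eq:compare} with $f=1$, the increment $N_t-N_s$ is within $CS=o(\sigma)$, in $L^1$, of a function of the noise in $[s,t]$. So every limit point is a continuous process with stationary independent increments. By the fourth moment bound, it has mean zero and variance $t$ at time $t$. Therefore $N/\sigma$ converges in law to $B$.

Apply Proposition \ref{prop:field} to the Fourier characters and sum. In the Sobolev space $\mathcal H^{-3}(\T^2)$, this gives
\[
\sup_{t\ge r_0}\E\bigl\|H(t,\cdot)-\E H(t,\cdot)-N_t\bigr\|_{\mathcal H^{-3}}\le CS=o(\sigma).
\]
Hence $(H-\E H)/\sigma$ converges in law to $B$ in $L^1_{\mathrm{loc}}(\R_{>0};\mathcal H^{-3})$, and in $\mathcal H^{-3}$ jointly at finitely many times. These spaces embed continuously in the spaces of distributions in the statement. The convergence now follows from \eqref{eq:rescale}, with $s_\eps=\sqrt D\,\sigma/\beta$. The bounds on $s_\eps$ follow from Theorem \ref{thm:scaling}.
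\end{proof}

\section{Technical proofs}\label{sec:tech}

\subsection{Proof of Lemma \ref{lem:second}}
Let $X$ be the difference of two independent Brownian motions on $\T^2$, and let $\sV_t=\int_0^tV(X_s)\,\dif s$. We have $P_{2s}V\le\beta^2\min(C\eps^{-2},\frac1{4\pi s}+C)$. Therefore
\begin{equation}\label{eq:green}
\sup_x\mathbb E_x\sV_t\le\beta^2\Bigl(\frac1{4\pi}\log_+\frac t{\eps^2}+C(1+t)\Bigr).
\end{equation}
We claim that $\sup_x\mathbb E_x\sV_{t_1}\le1-c\beta^2$ for $t_1=c_1\xi^2$, if $c_1$ is small. When $\beta$ is below a small constant, this follows from \eqref{eq:green} and the identity $\frac{\beta^2}{4\pi}\log(\xi^2/\eps^2)=1$. Otherwise $\xi\le C\eps$, and $\sV_{t_1}\le V(0)t_1\le\frac12$ after decreasing $c_1$.

Expanding the exponential and using the Markov property (Khas'minskii's argument), we get $\mathbb E_xe^{\sV_t}-1\le C\beta^{-2}\mathbb E_x\sV_t$ for $t\le t_1$. Since $0\le\widehat V\le\beta^2$, it follows that for $\|f\|=1$,
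\[
\Var\|fZ_t\|\le C\sum_k|\widehat f(k)|^2\int_0^te^{-4\pi^2|k|^2s}\,\dif s\le C\sqrt t\,\sR(f).
\]

Next let $\psi=\int_0^\infty e^{-as}P_{2s}V\,\dif s$, with $a=C_2/t_1$. For $C_2$ large,
\[
0<\psi\le1-c\beta^2+C\beta^2e^{-C_2}\le1 .
\]
Hence $(\Delta+V)\psi=a\psi-V(1-\psi)\le a\psi$. Pairing with the positive principal eigenfunction shows that the top eigenvalue of $\Delta+V$ is at most $a$. So $\E\cZ_t^2=\langle1,e^{t(\Delta+V)}1\rangle\le e^{at}$. By \eqref{eq:lower} and \eqref{eq:var}, we have $\E\log\cZ_t\ge-at/2$ and $\Var\log\cZ_t\le at$. Letting $t\to\infty$ gives the upper bounds on $|\gamma|$ and $\sigma^2$.

For the lower bound on $|\gamma|$, let $Z$ denote for the moment the kernel on $\R^2$. We use two known results.
\begin{enumerate}
\item[(i)] Let $\beta^2=\frac{2\pi}{|\log\eps|}\bigl(1+\frac\vartheta{|\log\eps|}\bigr)$ with $\vartheta$ fixed. Then $Z_1(x,y)\,\dif x\,\dif y$ converges vaguely in law to the stochastic heat flow, whose parameter is an increasing affine function of $\vartheta$ \cite{Tsai}.
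\item[(ii)] As that parameter tends to infinity, the mass that the stochastic heat flow gives to any bounded set tends to zero in probability \cite{CT,BCT}.
\end{enumerate}
Let $Q=[0,1)^2$ and $\eta>0$. The first moment bounds the mass outside a large ball, and (G4) gives monotonicity in $\beta$. So (i) and (ii) provide $\xi_1,\beta_1>0$ such that $\E\|\mathbf 1_{2Q}Z_1\|^{1/2}\le\eta$ whenever $\xi=\xi_1$ and $\beta\le\beta_1$.

We now apply a fractional moment argument as in \cite{CV}. Let $f$ be any probability measure on $Q$. Then $f*\mathbf 1_Q\le\mathbf 1_{2Q}$, so translation invariance and concavity give $\E\|fZ_1\|^{1/2}\le\eta$. For $\eta$ small, it follows that
\[
\sum_{z\in\mathbf Z^2}\E\langle f,Z_1\mathbf 1_{z+Q}\rangle^{1/2}\le\sum_{z\in\mathbf Z^2}\min\bigl(\eta,Ce^{-c|z|^2}\bigr)\le e^{-1}.
\]
Subadditivity of the square root and the Markov property give $\E\|fZ_n\|^{1/2}\le e^{-n}$. By diffusive scaling, for $\beta\le\beta_1$ and any $\xi$, the half moment of the mass started from a point decays at rate at least $c\xi^{-2}$. By (G4) this extends to $\beta_1\le\beta\le\beta_*$, where $\xi\asymp\eps$. By (G4) again it extends to the torus, whose periodized covariance is larger. Jensen's inequality gives $\gamma\le-c\xi^{-2}$.\qed

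\begin{rem}\label{rem:sub}
The same tools give tightness on the torus for every fixed $\theta<2\pi$. On the plane this is contained in \cite{CSZ20}. By \eqref{eq:green}, $\sup_x\mathbb E_x\sV_t\le\theta/2\pi+o(1)$ for bounded $t$. So $\E e^{2H}$ is bounded, and $\mathbb E_x[\sV_te^{\sV_t}]\le C_\theta\mathbb E_x\sV_t$. By (G1), $\E e^{-2H}\le(\E e^{2H})^3$. By (G3) and Cauchy--Schwarz, the expectation of $\sV_t$ for two polymers in the same noise, with endpoints differing by $x$, is at most
\[
\E[e^{-2H}]\,\mathbb E_x[\sV_te^{\sV_t}]\le C_\theta\,\mathbb E_x\sV_t .
\]
This is the intersection estimate from which tightness is deduced in \cite[Section 8]{CD}.
\end{rem}

\subsection{Proof of Lemma \ref{lem:uv}}
We may assume that $\|f\|=1$ and $\sR(f)<\infty$. Let $v_t=\Var(\langle f,Z_tg\rangle\mid g)$. Since $g$ is translation invariant in law,
\[
\E v_t=\sum_k\E|\widehat g(k)|^2\,\Var\widehat{fZ_t}(k).
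\]
The mild form of the equation gives
\[
\Var\widehat{fZ_t}(k)\le\int_0^te^{-4\pi^2|k|^2(t-s)}\,\E V[fZ_s]\,\dif s,
\]
with equality for $k=0$. The average of the right side over $t\in[r,2r]$ is at most $\min(1,(r|k|^2)^{-1})\Var\|fZ_{2r}\|$. By Lemmas \ref{lem:second} and \ref{lem:fourier}, some $t\in[r,2r]$ therefore satisfies
\[
\E v_t\le C\xi^{-2}\log(1/r)\sqrt r\,\sR(f)\le r^{1/8}\xi^8\sR(f).
\]
Fix this $t$, and let $L=-\log\langle f,P_tg\rangle$. We have $\Phi(f)=\E\log\langle f,Z_tg\rangle-\gamma t$ and $\gamma<0$. Applying \eqref{eq:lower} given $g$, and then $1+ab\le(1+a)(1+b)$, we get
\begin{align*}
\Phi(f)&\ge-\E\bigl[L+\tfrac12\log(1+e^{2L}v_t)\bigr]\\
&\ge-\E\bigl[L+\tfrac12\log(1+r^{1/8}e^{2L})\bigr]-\tfrac12\log\bigl(1+r^{-1/8}\E v_t\bigr).
\end{align*}
The last term is at least $-\sD(f)$. The expression in the last square brackets is a convex increasing function of $L$. By Jensen's inequality, $L\le\langle P_{t-r}f,-\log P_rg\rangle$, which is an average of variables distributed as $L_r$. So we may replace $L$ by $L_r$.\qed

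\subsection{Proof of Lemma \ref{lem:tube}}
Write $\zeta=\|fZ_t\|$, $q=c_0/S$ and $y=\ell^2/(tS)$. We may assume that $y\ge1$. Suppose that a continuous path moves farther than $\ell$ from its starting point. Then for some $k\ge0$, some dyadic subinterval $I\subset[0,t]$ of length $2^{-k}t$ and some signed coordinate direction, the increment $X_I$ of the path over $I$ in that direction is at least $a_k=c\ell2^{-k/4}$. With $v=a_k/|I|$, we have
\[
\mathbf 1\{X_I\ge a_k\}\le e^{-a_k^2/(2|I|)}\,e^{vX_I-v^2|I|/2}.
\]
By the Cameron--Martin formula and shear invariance, inserting the last exponential into the Feynman--Kac formula for $\zeta$ does not change its law. Subadditivity of $x\mapsto x^q$ gives
\[
\E(\zeta-\zeta^\ell)^q\le\sum_{k\ge0}2^{k+2}e^{-cy2^{k/2}}\,\E\zeta^q\le Ce^{-cy}\,\E\zeta^q .
\]
By Cauchy--Schwarz and \eqref{eq:twosided}, $\E(1-\zeta^\ell/\zeta)^{q/2}\le Ce^{-cy}$. Markov's inequality completes the proof.\qed

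\end{document}
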